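\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[english]{babel}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbE}{\mathbb E}
\newcommand{\Cov}{\mathop{\rm Cov}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\Id}{{\rm Id}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\epreuve}{\hspace{\fill}$\bigtriangleup$}
\newcommand{\NB}{{\par\medskip\noindent{\bf Remark:~}}}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1}}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Central limit theorem for a smooth diffeomorphism with zero entropy}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a volume preserving $C^\infty$ diffeomorphism $F$ of a compact manifold of dimension seven which has zero topological entropy and satisfies the classical central limit theorem. For every centered Lipschitz function $\phi$, the sums
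$$\Sigma_n=\sum_{k=0}^{n-1}\phi\circ F^k,$$
normalized by $\sqrt n$, converge to a Brownian motion, whose variance is positive outside a proper closed subspace of functions. This solves the $C^\infty$ case of a problem that Dolgopyat, Dong, Kanigowski and N\'andori (2022) solved in finite smoothness. The proof reads $\Sigma_n$ as a weakly dependent scenery summed along a non-commutative walk of zero speed.
\end{abstract}

\section{Introduction}

Let $M$ be a compact connected manifold and $F$ a diffeomorphism of $M$ preserving a smooth probability measure $\mu$. To a function $\phi$ with $\int\phi\,d\mu=0$ we attach the ergodic sums
$$\Sigma_n=\sum_{k=0}^{n-1}\phi\circ F^k,\quad n\geq 0,$$
viewed as random variables on $(M,\mu)$. One says that $F$ satisfies the {\it classical central limit theorem} if, for every smooth centered $\phi$, the sequence $n^{-1/2}\Sigma_n$ converges in law to a centered Gaussian variable of variance $\sigma^2(\phi)\geq0$, and if $\sigma^2$ is not identically zero.

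Since Sinai (1960) and Ratner (1973), this property has been established for many systems with some hyperbolicity, all of positive entropy. Entropy plays no role if $\phi$ may be chosen among measurable functions: Burton and Denker (1987) found in every aperiodic system a function obeying the central limit theorem, and Voln\'y (1999) obtained the invariance principle. For smooth functions, the first examples with zero entropy are due to Dolgopyat, Dong, Kanigowski and N\'andori (2022). They built an analytic flow with Gaussian limits under a non-classical normalization. For each finite $r$, they also built a $C^r$ diffeomorphism of zero entropy satisfying the classical theorem. The dimension of their manifold tends to infinity with $r$, and the $C^\infty$ case was left open. Dolgopyat, Fayad and Kanigowski (2022) settled the question in continuous time, by constructing analytic flows of zero metric entropy which satisfy the classical theorem. A limit theorem for the integrals along a flow does not pass to its time-one map, and as far as we know the problem has remained open for $C^\infty$ diffeomorphisms. We solve it here. Our example has zero {\it topological} entropy, and the limit theorem holds in functional form for all Lipschitz functions.

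We follow the scheme by which Guillotin-Plantard and Prieur (2008) extended the theorem of Kesten and Spitzer (1979) to dependent sceneries. One first freezes the walk, so that $\Sigma_n$ becomes a sum of weakly dependent variables with deterministic weights. One then proves a Gaussian approximation for arbitrary weights, cutting at a gap found by counting as in Utev (1990). Finally, the conditional variance is identified from the regularity of the weights. Nothing in this scheme requires the walk to be random. Ours is driven by an irrational rotation, as in Dolgopyat {\it et al.} (2022). Their walk lives in $\bbR^d$, and this is what limits its smoothness: over a Diophantine rotation, a $C^\infty$ walk in $\bbR^d$ is either bounded, which gives no mixing, or ballistic, which creates entropy. We let the walk live in a product of two matrix groups. The main new result is Proposition \ref{walk}, which provides a $C^\infty$ walk of zero speed whose positions at times $k$ and $k+n$ are always at distance at least of order $n/\log n$.

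Several other ideas are borrowed. The use of cumulants and of clusters of times for mixing group actions comes from Cohen and Conze (2017) and Bj\"orklund and Gorodnik (2020). The walk is built by successive conjugations, in the spirit of Anosov and Katok (1970). Lowering a Lyapunov exponent by turning the expanded direction towards the contracted one is the mechanism of Ma\~n\'e and Bochi (see Bochi (2002)). Wang and You (2013), building on Young (1997), carried it out for smooth quasi-periodic cocycles at points where the two directions are very close.

Section \ref{dep} describes the scenery and the way its dependence is measured. The model and the theorems are stated in Section \ref{res}. Section \ref{sw} constructs the walk, Section \ref{ex} deduces the examples, and Section \ref{proof} proves the limit theorem.

\section{Weak dependence conditions}\label{dep}

In a system of zero entropy the past determines the future, so the coefficients of Guillotin-Plantard and Prieur (2008), which condition on the whole past, cannot be used. We work instead with covariances of products, as in Doukhan and Louhichi (1999).

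\begin{defn}\label{coeff}
Let $(\xi_n)_{n\geq0}$ be a sequence of bounded real random variables. For $r\geq2$ and $q\geq0$, set
$$c_r(q)=\sup\big|\Cov(\xi_{n_1}\cdots\xi_{n_j},\ \xi_{n_{j+1}}\cdots\xi_{n_l})\big|,$$
the supremum being taken over $1\leq j<l\leq r$ and $n_1\leq\ldots\leq n_l$ with $n_{j+1}-n_j\geq q$.
\end{defn}

The scenery will be indexed by the group $G=PSL_2(\bbR)\times PSL_2(\bbR)$. Matrices carry the Euclidean operator norm, and $\|(h,h')\|=\max(\|h\|,\|h'\|)$ on $G$. Note that $\|h^{-1}\|=\|h\|\geq1$. Fix an irreducible cocompact lattice $\Gamma$ in $G$. For instance, take the norm one units of a maximal order in a quaternion division algebra over $\mathbb Q(\sqrt2)$ which splits at both real places. Then $Y=G/\Gamma$ is a compact connected manifold of dimension six. We give it the metric induced by a right-invariant metric on $G$, and we denote by $\nu$ its $G$-invariant probability measure. We write $\|\Phi\|_\Lip$ for the sum of the supremum norm and the Lipschitz constant of $\Phi$.

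By Kelmer and Sarnak (2009), the action of $G$ on $(Y,\nu)$ has a strong spectral gap. Theorem 1.1 of Bj\"orklund, Einsiedler and Gorodnik (2020) therefore applies, and reads as follows.

\begin{theo}\label{beg}\mbox{\bf [Bj\"orklund, Einsiedler and Gorodnik (2020)]}
For every $r\geq2$ there exist $C,\delta>0$ and an integer $l$ such that, for all $\Phi_1,\ldots,\Phi_r\in C^\infty(Y)$ and $h_1,\ldots,h_r\in G$,
\begin{equation}\label{mix}
\Big|\int\prod_{i=1}^r\Phi_i(h_iy)\,d\nu(y)-\prod_{i=1}^r\int\Phi_i\,d\nu\Big|\leq C\Big(\min_{i\neq j}\|h_ih_j^{-1}\|\Big)^{-\delta}\prod_{i=1}^r\|\Phi_i\|_{C^l}.
\end{equation}
\end{theo}

\NB After decreasing $\delta$, inequality (\ref{mix}) holds for Lipschitz functions, with $\|\cdot\|_\Lip$ in place of $\|\cdot\|_{C^l}$. Indeed, let $R$ be the minimum in (\ref{mix}). Smoothing each $\Phi_i$ at scale $\eta\leq1$ gives the bound $C(\eta+\eta^{-rl}R^{-\delta})\prod\|\Phi_i\|_\Lip$, and we take $\eta=R^{-\delta/(1+rl)}$. We always use (\ref{mix}) in this form.

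\section{Model and results}\label{res}

Let $\bbT=\bbR/\bbZ$ and $\alpha=(\sqrt5-1)/2$. A $C^\infty$ map $g:\bbT\to G$ generates the walk
$$g_0(x)=e,\qquad g_n(x)=g(x+(n-1)\alpha)\cdots g(x+\alpha)\,g(x).$$
On $M=\bbT\times Y$, with the measure $\mu=dx\otimes\nu$, we consider
\begin{equation}\label{F}
F(x,y)=(x+\alpha,\ g(x)y).
\end{equation}
This is a $C^\infty$ diffeomorphism preserving $\mu$, and $F^n(x,y)=(x+n\alpha,g_n(x)y)$. Thus $x$ determines the walk and $y$ determines the scenery. For a function $\phi$ on $M$ we put $\bar\phi(x)=\int\phi(x,y)\,d\nu(y)$. The symbol $\stackrel{\mathcal D}{\Longrightarrow}$ stands for weak convergence in the Skorohod space $\mathcal D([0,\infty),\bbR)$, and $(W_t)_{t\geq0}$ is a standard Brownian motion.

\begin{theo}\label{main}
There exists a volume preserving $C^\infty$ diffeomorphism $F$ of a compact connected manifold of dimension seven, with zero topological entropy, such that for every centered Lipschitz function $\phi$
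\begin{equation}\label{fclt}
\Big(\frac1{\sqrt n}\,\Sigma_{[nt]}\Big)_{t\geq0}\stackrel{\mathcal D}{\Longrightarrow}\big(\sigma(\phi)W_t\big)_{t\geq0}
\end{equation}
for some $\sigma(\phi)\geq0$, and such that $\sigma(\phi)>0$ for some $\phi$ of class $C^\infty$.
\end{theo}

We obtain it by constructing a walk to which the next theorem applies.

\begin{theo}\label{cond}
Let $F$ be given by (\ref{F}), and suppose that the walk has the two properties below.
\begin{itemize}
\item[$(A_1)$] $\displaystyle\lim_{n\to\infty}\frac1n\log\sup_{x\in\bbT}\|g_n(x)\|=0$.
\item[$(A_2)$] For some $c>0$ and all $n\geq2$, $\ \displaystyle\inf_{x\in\bbT}\|g_n(x)\|\geq c\,e^{n/(2\log n)}$.
\end{itemize}
Then:
\begin{itemize}
\item[(i)] The topological entropy of $F$ is zero.
\item[(ii)] There are $C,\delta>0$ such that, for all Lipschitz functions $\phi_1,\phi_2$, all $x\in\bbT$ and all $n\geq2$,
$$\Big|\int\phi_1(x,y)\,\phi_2(F^n(x,y))\,d\nu(y)-\bar\phi_1(x)\bar\phi_2(x+n\alpha)\Big|\leq C\|\phi_1\|_\Lip\|\phi_2\|_\Lip\,e^{-\delta n/\log n}.$$
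\item[(iii)] For every centered Lipschitz function $\phi$, the convergence (\ref{fclt}) holds under $\mu$, and also under $\nu$ for each fixed $x\in\bbT$, with
$$\sigma^2(\phi)=\sum_{k\in\bbZ}\int\psi\cdot\psi\circ F^k\,d\mu,\qquad\psi=\phi-\bar\phi.$$
\item[(iv)] The centered Lipschitz functions with $\sigma(\phi)=0$ form a closed subspace, which does not contain all centered $C^\infty$ functions.
\end{itemize}
\end{theo}

\NB By the variational principle, the metric entropy of $F$ vanishes too. By (iv), the variance is positive on an open dense set of centered $C^r$ functions, for every $1\leq r\leq\infty$.

\NB The rotation is a factor of $F$, so $F$ is not mixing, and our construction uses cut-off functions. We do not know whether an example can be mixing, or real analytic.

\section{Properties of the walk}\label{sw}

For $A:\bbT\to SL_2(\bbR)$ and $f:\bbT\to\bbR$ we write
$$A^{(n)}(x)=A(x+(n-1)\alpha)\cdots A(x),\qquad S_nf(x)=\sum_{i=0}^{n-1}f(x+i\alpha).$$

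\begin{pr}\label{walk}
There exist a $C^\infty$ map $A:\bbT\to SL_2(\bbR)$ and $c>0$ such that
\begin{itemize}
\item[(i)] $\displaystyle\lim_{n\to\infty}\frac1n\log\sup_x\|A^{(n)}(x)\|=0$,
\item[(ii)] for all $x\in\bbT$ and $n\geq2$,
$$\max\Big(\|A^{(n)}(x)\|,\ \|A^{(n)}(x+\tfrac12)\|\Big)\geq c\,e^{n/(2\log n)}.$$
\end{itemize}
\end{pr}

The map $A$ will be the limit of maps $A_k$ conjugate to diagonal ones. Step $k$ removes a fixed fraction of the expansion of $A_{k-1}$ by acting on a short arc $I_k$. On this arc the two invariant directions of $A_{k-1}$ are so close that the change is tiny in every $C^r$ norm. The orbits of $x$ and $x+\frac12$ meet $I_k$ at distant times, so one of them always keeps growing.

We use two classical facts on the golden mean (see Kuipers and Niederreiter (1974), Chapter 2). The distance from $j\alpha$ to $\bbZ$ is at least $1/(3|j|)$ for every integer $j\neq0$. Moreover, by Koksma's inequality, there is a constant $C_0$ such that for every $f$ of bounded variation
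\begin{equation}\label{koksma}
\Big|S_nf(x)-n\int f\Big|\leq C_0\,{\rm Var}(f)\log(n+1).
\end{equation}

\step{Choice of the parameters:}
Let $\chi$ be an even $C^\infty$ function on $\bbR$, non-increasing on $[0,\infty)$, equal to $1$ on $[0,\frac1{200}]$ and to $0$ on $[\frac1{150},\infty)$. Put $\lambda=1-\frac1{20}\int\chi$, so that $\frac12<\lambda<1$. Let $m_0$ be a large integer. For $k\geq1$ define
$$m_k=m_{k-1}^2,\qquad\Delta_k=\frac{\lambda^{k-1}m_k}{20},\qquad h_k=\frac{\Delta_k}{100},\qquad I_k=\Big[-\frac1{100m_k},\frac1{100m_k}\Big]\subset\bbT,$$
and let $\chi_k(x)=\chi(m_kx)$ for $|x|\leq\frac12$. This function is supported in the interior of $I_k$ and equals $1$ on $I_{k+1}$. For $k\geq0$ set
$$\gamma_k=\exp(\Delta_1+\cdots+\Delta_k),\qquad f_k=1-\sum_{i=1}^k\Delta_i\chi_i.$$
Since $\int\Delta_i\chi_i=\lambda^{i-1}(1-\lambda)$, we have $\int f_k=\lambda^k$. We take $m_0$ so large that, for all $k\geq1$,
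\begin{equation}\label{par}
\Delta_k\geq m_k^{9/10},\qquad\Delta_1+\cdots+\Delta_{k-1}\leq\frac{m_{k-1}}{10},\qquad m_{k-1}\leq h_k,
\end{equation}
and
\begin{equation}\label{birk}
|S_nf_{k-1}(x)-n\lambda^{k-1}|\leq h_k\qquad(x\in\bbT,\ 0\leq n\leq m_{k+1}).
\end{equation}
The last bound follows from (\ref{koksma}), because ${\rm Var}(f_{k-1})\leq m_{k-1}$, $m_{k+1}=m_{k-1}^4$ and $h_k\geq m_{k-1}^{9/5}/100$.

If $j\neq0$ and $I_k+j\alpha$ meets $I_k$ or $I_k+\frac12$, then $2j\alpha$ lies within $1/(25m_k)$ of $\bbZ$, which forces $|j|>4m_k$. We have thus the following separation property.
\begin{itemize}
\item[${\bf(S)}$] When $j$ ranges over a set of integers of diameter at most $4m_k$, the arcs $I_k+j\alpha$ and $I_k+\frac12+j\alpha$ are all disjoint.
\end{itemize}

\step{Construction of the approximations:}
Let
$$a(t)=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad v(s)=\begin{pmatrix}1&0\\s&1\end{pmatrix}.$$
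These matrices satisfy
\begin{equation}\label{comm}
a(t)u(s)=u(se^{2t})a(t),\qquad a(t)v(s)=v(se^{-2t})a(t).
\end{equation}
Put $\beta_k=e^{\Delta_k\chi_k}-1$. For $x\in I_k$ define
\begin{align*}
Z_k(x+j\alpha)&=v\big(-\gamma_{k-1}^{-1}\,\beta_k(x)\,e^{-2S_jf_{k-1}(x)}\big),&&1\leq j\leq m_k,\\
Z_k(x-j\alpha)&=u\big(-\gamma_{k-1}\,\beta_k(x)\,e^{-2S_jf_{k-1}(x-j\alpha)}\big),&&0\leq j\leq m_k,
\end{align*}
and let $Z_k=\Id$ elsewhere. By ${\bf(S)}$, and because $\beta_k$ vanishes near the ends of $I_k$, this is a well defined $C^\infty$ map on $\bbT$. Finally, set
$$B_0=u(-1),\qquad B_k=B_{k-1}Z_k,\qquad A_k(x)=B_k(x+\alpha)\,a(f_k(x))\,B_k(x)^{-1}.$$
By construction,
\begin{equation}\label{diag}
A_k^{(n)}(x)=B_k(x+n\alpha)\,a(S_nf_k(x))\,B_k(x)^{-1}.
\end{equation}

\begin{lem}\label{approx}
For $k\geq1$, let $\Lambda_k=I_k\cup(I_k+m_k\alpha)\cup(I_k-(m_k+1)\alpha)$.
\begin{itemize}
\item[(a)] $A_k=A_{k-1}$ outside $\Lambda_k$.
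\item[(b)] $\|B_k(x)\|\leq e^{2\Delta_k}\leq e^{h_{k+1}}$ for all $x$.
\item[(c)] The sequence $(A_k)$ converges in $C^\infty$ to a map $A:\bbT\to SL_2(\bbR)$. There is a constant $C$ such that $\|A_k(x)-A_{k-1}(x)\|\leq Ce^{-\Delta_k}$ for all $k\geq1$ and $x\notin I_k$.
\end{itemize}
\end{lem}

Let us first deduce the proposition from this lemma.

\step{Proof of Proposition \ref{walk}:}
Let $K=\sup_{k,x}\|A_k(x)\|$, which is finite by (c). Call a pair $(x,n)$ {\it $k$-free} if $0\leq n\leq m_{k+1}$ and none of the points $x+i\alpha$, $0\leq i<n$, belongs to $\Lambda_{k+1}$.

A point $z\notin\Lambda_{k+1}$ lies in no arc $I_j$ with $j\geq k+1$. By (a), (c) and (\ref{par}),
$$\|A(z)-A_k(z)\|\leq C\sum_{j\geq k+2}e^{-\Delta_j}\leq C'\exp\big(-m_{k+1}^{9/5}\big).$$
Hence, for $k$ large enough and every $k$-free pair,
\begin{equation}\label{free}
\|A^{(n)}(x)-A_k^{(n)}(x)\|\leq C'\,nK^{n}\exp\big(-m_{k+1}^{9/5}\big)\leq1.
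\end{equation}

{\it Assertion (i).} By (\ref{free}), (\ref{diag}), (\ref{birk}) and (b), a $k$-free pair satisfies
$$\|A^{(n)}(x)\|\leq2\exp(n\lambda^k+3h_{k+1}).$$
By ${\bf(S)}$, an orbit segment of length $m_{k+1}$ visits each of the three arcs of $\Lambda_{k+1}$ at most once. Removing these visits leaves at most four $k$-free segments. Therefore
$$\sup_x\|A^{(m_{k+1})}(x)\|\leq16K^3\exp(m_{k+1}\lambda^k+12h_{k+1})\leq16K^3\exp(2m_{k+1}\lambda^k).$$
The sequence $\log\sup_x\|A^{(n)}(x)\|$ is non-negative and subadditive, and $\lambda^k\to0$. This gives (i).

{\it Assertion (ii).} All the norms are at least $1$, so it suffices to consider large $n$. Choose $k$ with $m_k\leq n<m_{k+1}$.

At least one of the pairs $(x,n)$ and $(x+\frac12,n)$ is $k$-free. Otherwise $x$ would belong to $I_{k+1}+j\alpha$ and to $I_{k+1}+\frac12+j'\alpha$ for some $j,j'\in[-2m_{k+1},m_{k+1}]$, contrary to ${\bf(S)}$. Let $(z,n)$ be such a pair.

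By ${\bf(S)}$ again, the orbit of $z$ visits $I_k$ at most $1+n/(4m_k)$ times before time $n$. Since $f_k=f_{k-1}-\Delta_k\chi_k$, we get from (\ref{diag}), (\ref{birk}) and (b)
$$\log\|A_k^{(n)}(z)\|\geq S_nf_k(z)-4\Delta_k\geq n\lambda^{k-1}-h_k-\Delta_k\Big(1+\frac n{4m_k}\Big)-4\Delta_k.$$
As $n\geq m_k$, the terms subtracted on the right add up to at most $6\Delta_kn/m_k=\frac3{10}n\lambda^{k-1}$. Moreover $\log n\geq2^k\log m_0$, so that $\lambda^{k-1}\geq2^{-k}\geq1/\log n$. Together with (\ref{free}), this yields $\|A^{(n)}(z)\|\geq e^{n/(2\log n)}-1$, and (ii) follows. \epreuve

\step{Proof of Lemma \ref{approx}:}
We begin by comparing $A_k$ with $A_{k-1}$. Outside $I_k$ we have $f_k=f_{k-1}$. The exponents in the definition of $Z_k$ were chosen so that, by (\ref{comm}),
$$Z_k(z+\alpha)\,a(f_{k-1}(z))=a(f_{k-1}(z))\,Z_k(z)$$
for $z\in I_k+j\alpha$ with $-m_k\leq j\leq m_k-1$, $j\neq0$. The same identity is trivial when $z\notin I_k+j\alpha$ for all $-m_k-1\leq j\leq m_k$. This proves (a). On the two outer arcs of $\Lambda_k$, one of $Z_k(z)$ and $Z_k(z+\alpha)$ is the identity, and therefore
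\begin{equation}\label{ends}
\begin{array}{ll}
A_k(z)=A_{k-1}(z)\,(B_{k-1}Z_k^{-1}B_{k-1}^{-1})(z),&z\in I_k+m_k\alpha,\\[3pt]
A_k(z)=(B_{k-1}Z_kB_{k-1}^{-1})(z+\alpha)\,A_{k-1}(z),&z\in I_k-(m_k+1)\alpha.
\end{array}
\end{equation}

We turn to the central arc. We claim that $B_{k-1}=u(-\gamma_{k-1})$ on $I_k$. This is true for $k=1$. If it is true for $k$, then $B_k=u(-\gamma_{k-1}e^{\Delta_k\chi_k})$ on $I_k$, which equals $u(-\gamma_k)$ on $I_{k+1}$. This proves the claim.

Fix $x\in I_k$ and write $\gamma=\gamma_{k-1}$, $t=\Delta_k\chi_k(x)$ and $b=-(e^t-1)/\gamma$. By (\ref{comm}),
$$Z_k(x+\alpha)\,a(f_k(x))=a(f_{k-1}(x))\,v(b)\,a(-t).$$
Since $B_k(x)^{-1}=u(\gamma e^t)$, we obtain
\begin{align*}
A_{k-1}(x)^{-1}A_k(x)&=u(-\gamma)\,v(b)\,a(-t)\,u(\gamma e^t)\\
&=\begin{pmatrix}e^t&-\gamma\\b&1\end{pmatrix}\begin{pmatrix}e^{-t}&\gamma\\0&e^t\end{pmatrix}=v(be^{-t}).
\end{align*}
In other words,
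\begin{equation}\label{tip}
A_k=A_{k-1}\;v\Big(-\frac{1-e^{-\Delta_k\chi_k}}{\gamma_{k-1}}\Big)\qquad\mbox{on }I_k.
\end{equation}

We now estimate these factors. Fix $r\geq0$ and use the submultiplicative norm $\|V\|_r=\sum_{i\leq r}\sup\|\partial^iV\|/i!$. We write $P_k$ for any quantity bounded by $C_rm_k^{C_r}$ with $C_r$ independent of $k$. The functions $\Delta_k\chi_k$ and $S_jf_{k-1}$, $j\leq m_k$, have $C^r$ norms at most $P_k$. For a real function $w$ one has $\|e^w\|_r\leq C_r(1+\|w\|_r)^re^{\max w}$. Also, $1\leq\gamma_{k-1}\leq e^{h_k}$ by (\ref{par}). With (\ref{birk}), it follows that on the arcs $I_k\pm j\alpha$, $0\leq j\leq m_k$,
\begin{equation}\label{Z}
\|Z_k^{\pm1}-\Id\|_r\leq P_k\exp\big(\Delta_k+3h_k-2j\lambda^{k-1}\big),
\end{equation}
and that one can take $P_k=1$ when $r=0$.

In particular $\|Z_k\|_0\leq e^{3\Delta_k/2}$, so that by (\ref{par})
$$\|B_k\|_0\leq2\exp\Big(\frac32\sum_{i\leq k}\Delta_i\Big)\leq e^{2\Delta_k}\leq e^{m_k}\leq e^{h_{k+1}}.$$
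This is (b). Since $m_1\cdots m_k\leq m_k^2$ and $2^k\leq m_k$, a product $P_1\cdots P_k$ is again of the form $P_k$. The same computation thus gives $\|B_{k-1}^{\pm1}\|_r\leq P_ke^{h_k}$ for all $k\geq1$. Here we used that the inverse of a matrix of $SL_2(\bbR)$ is linear in its entries.

Apply (\ref{Z}) with $j=m_k$, noting that $2m_k\lambda^{k-1}=40\Delta_k$. The two correcting factors in (\ref{ends}) differ from the identity, in $C^r$ norm, by at most
\begin{equation}\label{small}
P_k\exp(\Delta_k+5h_k-40\Delta_k)\leq C_re^{-\Delta_k}.
\end{equation}
For $k\geq2$, the correcting factor in (\ref{tip}) differs from the identity by at most
$$P_k/\gamma_{k-1}\leq P_ke^{-\Delta_{k-1}}\leq P_k\exp\big(-m_k^{9/20}\big).$$
Hence $A_k=V_kA_{k-1}V_k'$ with smooth maps $V_k,V_k'$ such that
$$\sum_k\big(\|V_k-\Id\|_r+\|V'_k-\Id\|_r\big)<\infty$$
for every $r$. The sequence $(A_k)$ is therefore bounded, and then Cauchy, in each $C^r$. The last assertion of (c) follows from (a), (\ref{ends}) and (\ref{small}) with $r=0$. \epreuve

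\section{Examples}\label{ex}

\subsection{Example 1: a diffeomorphism in dimension seven}
Let $A$ be the map of Proposition \ref{walk}, and let $g(x)$ be the image in $G$ of the pair $\big(A(x),A(x+\frac12)\big)$. Then
$$\|g_n(x)\|=\max\Big(\|A^{(n)}(x)\|,\ \|A^{(n)}(x+\tfrac12)\|\Big).$$
The two assertions of Proposition \ref{walk} give $(A_1)$ and $(A_2)$. Theorem \ref{cond} applies to the diffeomorphism (\ref{F}) of $\bbT\times Y$, and this proves Theorem \ref{main}.

\subsection{Example 2: a flow with zero topological entropy}
Let $(F_t)$ be the suspension of Example 1 under the constant roof $1$. It is a volume preserving $C^\infty$ flow on a compact manifold of dimension eight, and it has the same topological entropy as $F$, namely zero.

Let $\Psi$ be a centered Lipschitz function on the suspension. Then $\phi=\int_0^1\Psi(\cdot,s)\,ds$ is a centered Lipschitz function on $M$, and $\int_0^T\Psi(F_t(p,s))\,dt$ differs from $\Sigma_{[T]}(p)$ by at most $4\|\Psi\|_\infty$. So the integrals of $\Psi$ satisfy the functional central limit theorem with variance $\sigma^2(\phi)$. Every smooth $\phi$ comes from a smooth $\Psi$, so this variance is not identically zero.

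\section{Proof of Theorem \ref{cond}}\label{proof}

We deal with (i) and (ii) first. For (iii) we freeze the walk, establish the convergence of the finite-dimensional distributions, and then check tightness. Assertion (iv) comes last.

\step{Proof of the vanishing of the entropy:}
Trivialize the tangent bundle of $Y$ by the right-invariant vector fields of $G$. In this frame, the derivative of $g_n(x)y$ with respect to $y$ is ${\rm Ad}(g_n(x))$. Its derivative with respect to $x$ is
$$\sum_{j=0}^{n-1}{\rm Ad}\big(g_{n-j-1}(x+(j+1)\alpha)\big)\,(g'g^{-1})(x+j\alpha).$$
Since $\|{\rm Ad}(h)\|\leq C\|h\|^2$, assumption $(A_1)$ shows that the Lipschitz constant $L_n$ of $F^n$ is $e^{o(n)}$. The entropy of a Lipschitz map is bounded by the dimension times the positive part of the logarithm of its Lipschitz constant (Katok and Hasselblatt (1995), Theorem 3.2.9). Thus
$$h_{\rm top}(F)=\frac1nh_{\rm top}(F^n)\leq\frac7n\log^+L_n\longrightarrow0.$$

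\step{Proof of the decay of correlations:}
Apply (\ref{mix}) with $r=2$ to the functions $\phi_1(x,\cdot)$ and $\phi_2(x+n\alpha,\cdot)$ and to the elements $e$ and $g_n(x)$. Assertion (ii) then follows from $(A_2)$.

\step{Proof of the convergence of the finite-dimensional distributions:}
Let $\phi$ be a centered Lipschitz function and $\psi=\phi-\bar\phi$. Fix $x\in\bbT$. On the probability space $(Y,\nu)$, consider the centered and uniformly bounded variables
$$\xi_n(y)=\psi\big(x+n\alpha,\ g_n(x)y\big),\quad n\geq0.$$
We have $\Sigma_n=\sum_{i<n}\xi_i+S_n\bar\phi(x)$, and the last term is $O(\log n)$ by (\ref{koksma}). It is therefore enough to prove (\ref{fclt}) for the partial sums of $(\xi_n)$. The convergence under $\mu$ follows by integrating over $x$. In what follows, constants may depend on $\psi$ and $r$, but not on $x$.

The next lemma says that the scenery read along the frozen walk is weakly dependent.

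\begin{lem}\label{wd}
For every $r\geq2$, the coefficients of the sequence $(\xi_n)$ satisfy
$$c_r(q)\leq C\exp\big(-q^{3^{-r}}\big),\qquad q\geq0.$$
\end{lem}

We postpone its proof and continue with the theorem. Recall that the joint cumulant of $X_1,\ldots,X_r$ is
$$\kappa(X_1,\ldots,X_r)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{J\in\pi}\bbE\Big(\prod_{i\in J}X_i\Big),$$
where $\pi$ runs over the partitions of $\{1,\ldots,r\}$. It is multilinear, and it vanishes when the variables split into two non-empty independent groups. We write $\kappa_r(X)=\kappa(X,\ldots,X)$.

Let $n_1\leq\ldots\leq n_r$, and let $q=n_{j+1}-n_j$ be the largest gap, so that $q\geq(n_r-n_1)/r$. Replace the vector $(\xi_{n_i})_{i>j}$ by a copy independent of $(\xi_{n_i})_{i\leq j}$. Each moment in the formula above changes by at most $c_r(q)$, and the cumulant becomes zero. Hence
$$|\kappa(\xi_{n_1},\ldots,\xi_{n_r})|\leq C\,c_r\big((n_r-n_1)/r\big).$$
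There are at most $r(D+1)^{r-1}$ tuples of integers with a given minimum and with diameter $D$, and $\sum_D(D+1)^{r-1}c_r(D/r)$ is bounded by Lemma \ref{wd}. Consequently, for arbitrary real weights $(w_i)$ supported in an interval of $N$ integers,
\begin{equation}\label{cum}
\Big|\kappa_r\Big(\sum_iw_i\xi_i\Big)\Big|\leq C\,N\max_i|w_i|^r,\qquad r\geq2.
\end{equation}

Fix real numbers $\theta_1,\ldots,\theta_p$ and times $0\leq t_1\leq\ldots\leq t_p$. Set
$$w_{n,i}=\sum_{l=1}^p\theta_l{\bf1}_{\{i<[nt_l]\}},\qquad T_n=\frac1{\sqrt n}\sum_{i\geq0}w_{n,i}\,\xi_i.$$
The variable $T_n$ is centered, and (\ref{cum}) gives $\kappa_r(T_n)=O(n^{1-r/2})$, which tends to zero for every $r\geq3$.

\step{Estimation of the conditional variance:}
For $k\geq0$, let
$$\rho_k(z)=\int\psi(z,y)\,\psi(F^k(z,y))\,d\nu(y).$$
These functions are continuous on $\bbT$, and $\sum_k\|\rho_k\|_\infty<\infty$ by (ii). The invariance of $\nu$ gives $\bbE(\xi_i\xi_{i+k})=\rho_k(x+i\alpha)$, whence
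$$\bbE(T_n^2)=\sum_{k\in\bbZ}\ \frac1n\sum_{i\geq0}w_{n,i}\,w_{n,i+|k|}\,\rho_{|k|}(x+i\alpha).$$
For fixed $k$, we have $w_{n,i+|k|}=w_{n,i}$ except for at most $p|k|$ values of $i$. Since the rotation is uniquely ergodic, the term of index $k$ converges to
$$\Big(\sum_{l,l'}\theta_l\theta_{l'}\min(t_l,t_{l'})\Big)\int_\bbT\rho_{|k|}(z)\,dz.$$
This term is also bounded by $C\|\rho_{|k|}\|_\infty$, uniformly in $n$. By dominated convergence,
$$\bbE(T_n^2)\longrightarrow\sigma^2(\phi)\sum_{l,l'}\theta_l\theta_{l'}\min(t_l,t_{l'}).$$
In particular $\sigma^2(\phi)\geq0$. All the cumulants of $T_n$, and hence all its moments, converge to those of the Gaussian variable $\sigma(\phi)\sum_l\theta_lW_{t_l}$. So $T_n$ converges in law to this variable, and the Cram\'er--Wold device gives the convergence of the finite-dimensional distributions.

\step{Proof of Lemma \ref{wd}:}
It suffices to bound, for each $r\geq2$, the covariance of $\xi_{n_1}\cdots\xi_{n_j}$ and $\xi_{n_{j+1}}\cdots\xi_{n_r}$ by $C\exp(-q^{3^{-r}})$, where $n_1\leq\ldots\leq n_r$ and $q=n_{j+1}-n_j$. The variables being bounded, we may assume $q\geq2$.

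Put $\ell_i=q^{3^{i-r}}$ for $0\leq i\leq r$. There are $r$ disjoint intervals $[\ell_i,\ell_{i+1})$ and only $r-1$ gaps $n_{s+1}-n_s$. So there is a number $\ell$ with $q^{3^{-r}}\leq\ell\leq q^{1/3}$ such that no gap lies in $[\ell,\ell^3)$.

Cut the sequence $n_1,\ldots,n_r$ at every gap of size at least $\ell^3$. One of these cuts is between $n_j$ and $n_{j+1}$. We obtain blocks $J_1,\ldots,J_d$ of indices, with first times $\tau_1<\ldots<\tau_d$. Each block spans at most $r\ell$ units of time, and $\tau_{s+1}-\tau_s\geq\ell^3$. For each block,
$$\prod_{i\in J_s}\xi_{n_i}(y)=\Phi_s\big(g_{\tau_s}(x)y\big),\qquad\Phi_s(y)=\prod_{i\in J_s}\psi\big(x+n_i\alpha,\ g_{n_i-\tau_s}(x+\tau_s\alpha)\,y\big).$$
The functions $\Phi_s$ are uniformly bounded. The maps $y\mapsto g(z)y$ are uniformly Lipschitz, so $\|\Phi_s\|_\Lip\leq Ce^{C\ell}$. On the other hand, for $s<s'$, assumption $(A_2)$ yields
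$$\|g_{\tau_{s'}}(x)\,g_{\tau_s}(x)^{-1}\|=\|g_{\tau_{s'}-\tau_s}(x+\tau_s\alpha)\|\geq c'\exp\big((\tau_{s'}-\tau_s)^{2/3}\big)\geq c'e^{\ell^2}.$$

Apply (\ref{mix}) three times: to all the blocks, to those on the left of the cut at $j$, and to those on its right. In each case the expectation equals the product of the corresponding integrals $\int\Phi_s\,d\nu$, up to an error $Ce^{C\ell-\delta\ell^2}$. These products cancel in the covariance, which is thus at most
$$Ce^{C\ell-\delta\ell^2}\leq C'e^{-\ell}\leq C'\exp\big(-q^{3^{-r}}\big).$$
\epreuve

\step{Proof of the tightness:}
A centered variable $X$ satisfies $\bbE(X^4)=\kappa_4(X)+3\kappa_2(X)^2$. So (\ref{cum}) gives, for all integers $0\leq s\leq s'$,
$$\bbE\Big(\Big(\sum_{s\leq i<s'}\xi_i\Big)^4\Big)\leq C(s'-s)^2.$$
Let $X_n(t)=n^{-1/2}\sum_{i<[nt]}\xi_i$ and $t_1\leq t\leq t_2$. If $t_2-t_1<1/n$, one of the increments $X_n(t)-X_n(t_1)$ and $X_n(t_2)-X_n(t)$ is zero. Otherwise $[nt_2]-[nt_1]\leq2n(t_2-t_1)$. In both cases, by the Cauchy--Schwarz inequality,
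$$\bbE\Big(|X_n(t)-X_n(t_1)|^2\,|X_n(t_2)-X_n(t)|^2\Big)\leq C(t_2-t_1)^2.$$
Theorem 13.5 of Billingsley (1999) now gives the convergence on every bounded time interval. This completes the proof of (iii).

\step{Proof of the non-degeneracy:}
By (ii) and (iii), $\sigma^2$ is a continuous non-negative quadratic form on the space of centered Lipschitz functions. Its zeros therefore form a closed subspace.

Take $\Phi\in C^\infty(Y)$ with $\int\Phi\,d\nu=0$ and $\int\Phi^2\,d\nu=1$, and set
$$\varepsilon_k=\sup_x\Big|\int\Phi(y)\,\Phi(g_k(x)y)\,d\nu(y)\Big|.$$
By (ii), there is an integer $k_0$ such that $\sum_{k>k_0}\varepsilon_k\leq\frac14$. Let $b$ be a non-zero $C^\infty$ function on $\bbT$, supported in an arc which is disjoint from its translates by $\alpha,\ldots,k_0\alpha$. Put $\phi(x,y)=b(x)\Phi(y)$, so that $\bar\phi=0$. The correlation $\int\phi\cdot\phi\circ F^k\,d\mu$ vanishes for $1\leq|k|\leq k_0$, and it is at most $\varepsilon_{|k|}\int b^2$ in absolute value for $|k|>k_0$. Hence
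$$\sigma^2(\phi)\geq\frac12\int_\bbT b^2>0,$$
which proves (iv). \epreuve

\begin{thebibliography}{99}
\small
\bibitem{AK} Anosov, D. V. and Katok, A. B. (1970). New examples in smooth ergodic theory. Ergodic diffeomorphisms. {\it Trans. Moscow Math. Soc.} {\bf 23}.
\bibitem{Bi} Billingsley, P. (1999). {\it Convergence of Probability Measures}, 2nd ed. Wiley.
\bibitem{BEG} Bj\"orklund, M., Einsiedler, M. and Gorodnik, A. (2020). Quantitative multiple mixing. {\it J. Eur. Math. Soc.} {\bf 22}.
\bibitem{BG} Bj\"orklund, M. and Gorodnik, A. (2020). Central limit theorems for group actions which are exponentially mixing of all orders. {\it J. Anal. Math.} {\bf 141}.
\bibitem{Bo} Bochi, J. (2002). Genericity of zero Lyapunov exponents. {\it Ergodic Theory Dynam. Systems} {\bf 22}.
\bibitem{BD} Burton, R. and Denker, M. (1987). On the central limit theorem for dynamical systems. {\it Trans. Amer. Math. Soc.} {\bf 302}.
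\bibitem{CC} Cohen, G. and Conze, J.-P. (2017). CLT for random walks of commuting endomorphisms on compact abelian groups. {\it J. Theoret. Probab.} {\bf 30}.
\bibitem{DDKN} Dolgopyat, D., Dong, C., Kanigowski, A. and N\'andori, P. (2022). Flexibility of statistical properties for smooth systems satisfying the central limit theorem. {\it Invent. Math.} {\bf 230}.
\bibitem{DFK} Dolgopyat, D., Fayad, B. and Kanigowski, A. (2022). Smooth zero entropy flows satisfying the classical central limit theorem. Preprint.
\bibitem{DL} Doukhan, P. and Louhichi, S. (1999). A new weak dependence condition and applications to moment inequalities. {\it Stochastic Process. Appl.} {\bf 84}.
\bibitem{GP} Guillotin-Plantard, N. and Prieur, C. (2008). Limit theorem for random walk in weakly dependent random scenery. arXiv preprint.
\bibitem{KH} Katok, A. and Hasselblatt, B. (1995). {\it Introduction to the Modern Theory of Dynamical Systems}. Cambridge University Press.
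\bibitem{KeSa} Kelmer, D. and Sarnak, P. (2009). Strong spectral gaps for compact quotients of products of $PSL(2,\bbR)$. {\it J. Eur. Math. Soc.} {\bf 11}.
\bibitem{KS} Kesten, H. and Spitzer, F. (1979). A limit theorem related to a new class of self similar processes. {\it Z. Wahrsch. Verw. Gebiete} {\bf 50}.
\bibitem{KN} Kuipers, L. and Niederreiter, H. (1974). {\it Uniform Distribution of Sequences}. Wiley.
\bibitem{Ra} Ratner, M. (1973). The central limit theorem for geodesic flows on $n$-dimensional manifolds of negative curvature. {\it Israel J. Math.} {\bf 16}.
\bibitem{Si} Sinai, Ya. G. (1960). The central limit theorem for geodesic flows on manifolds of constant negative curvature. {\it Soviet Math. Dokl.} {\bf 1}.
\bibitem{Ut} Utev, S. A. (1990). Central limit theorem for dependent random variables. In {\it Probability Theory and Mathematical Statistics}, Vol. II (Vilnius, 1989).
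\bibitem{Vo} Voln\'y, D. (1999). Invariance principles and Gaussian approximation for strictly stationary processes. {\it Trans. Amer. Math. Soc.} {\bf 351}.
\bibitem{WY} Wang, Y. and You, J. (2013). Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles. {\it Duke Math. J.} {\bf 162}.
\bibitem{Yo} Young, L.-S. (1997). Lyapunov exponents for some quasi-periodic cocycles. {\it Ergodic Theory Dynam. Systems} {\bf 17}.
\end{thebibliography}

\end{document}
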